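# The cube-root law for learning and sketching submodular functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best factor within which a monotone submodular function on $n$ items can be learned from polynomially many random examples, or stored in polynomially many bits, was known to lie between $\Omega(n^{1/3}/\log n)$ and $O(\sqrt n)$. We show that it is $\Theta((n/\log n)^{1/3})$. We give a polynomial-time learner with factor $O(n^{1/3})$ under every distribution. We also prove that every monotone submodular function is within a factor $(3n)^{1/3}$ of a coverage function.

## 1. Introduction

Let $n\ge2$. A *polymatroid* is a monotone submodular function $f:2^{[n]}\to\mathbb R_{\ge0}$ with $f(\emptyset)=0$. A function $h$ *$\alpha$-approximates* $f$ at $S$ if $h(S)\le f(S)\le\alpha h(S)$.

- A *PMAC learner* with factor $\alpha$ [3] receives independent examples $(S,f(S))$, with $S$ drawn from an arbitrary unknown distribution. With probability $1-\delta$, its hypothesis must $\alpha$-approximate $f$ on a $1-\varepsilon$ fraction of that distribution.
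- An *$\alpha$-sketch* [1] is a bit string describing a function that $\alpha$-approximates $f$ everywhere. Its size excludes the $n$ singleton values rounded to powers of two, which fix the scale.
- A *coverage function* is a nonnegative combination of functions $S\mapsto\mathbf 1[S\cap W\ne\emptyset]$.

### Previous results

Goemans, Harvey, Iwata and Mirrokni [8] showed that every polymatroid is $\sqrt n$-approximated by the square root of a linear function. Balcan and Harvey [3] used this to PMAC-learn with factor $O(\sqrt n)$. They also proved a lower bound of $\Omega(n^{1/3}/\log n)$ for learning and for sketching, even for matroid rank functions.

Balcan, Constantin, Iwata and Wang [2] and Badanidiyuru et al. [1] showed that $\tilde\Theta(\sqrt n)$ is the right factor for the larger classes of XOS and subadditive valuations. The gap of $\tilde\Theta(n^{1/6})$ for submodular valuations, noted in [2, §3], remained. Cohavi and Dobzinski [6] gave faster $\tilde O(\sqrt n)$-sketches. For approximation by coverage functions, Devanur et al. [7] recorded the bounds $\Omega(n^{1/3}/\log^2n)$ and $O(\sqrt n\log n)$.

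To our knowledge, no exponent below $1/2$ was known for any of these three problems, even with unbounded computation.

### New results

**Theorem 1 (structure).** For every polymatroid $f$ there is a coverage function $h$ with $h\le f\le(3n)^{1/3}h$.

**Theorem 2 (efficient learning).** Let $1\le k\le n$ and $L_k=\sum_{j=1}^k\binom nj\le n^k$. Polymatroids are PMAC-learnable with factor $10\lceil(n/k)^{1/3}\rceil$ in time $\mathrm{poly}(L_k,1/\varepsilon,\log(1/\delta))$. They have sketches of size $L_k\,\mathrm{poly}(n)$ with the same factor.

For $k=1$ this is a polynomial-time learner with factor $10\lceil n^{1/3}\rceil$. It uses $O((n^3\log n+\log(1/\delta))/\varepsilon)$ examples.

**Theorem 3 (sharp upper bound).** Let $\ell$ be an integer with $\log_2n\le\ell\le n^{1/4}$. Polymatroids have $O((n/\ell)^{1/3})$-sketches of size $2^{O(\ell)}$. They are PMAC-learnable with this factor from $(2^{O(\ell)}+O(\log(1/\delta)))/\varepsilon$ examples, with no bound claimed on running time.

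**Theorem 4 (lower bounds).** Let $\alpha\ge1$ and suppose $b=\lfloor n/(880\alpha^3)\rfloor\ge3$. For matroid rank functions, $\alpha$-sketches need at least $2^{b-2}$ bits, and PMAC learning with factor $\alpha$ and $\varepsilon=\delta=1/10$ needs more than $2^{b-3}$ examples. Moreover, approximating matroid rank functions by coverage functions requires a factor $\Omega((n/\log n)^{1/3})$.

The upper bounds are the main contribution. Theorem 4 uses the construction of [3] with retuned parameters. Together the theorems give:

- The optimal factor for polynomial sketch size, and for polynomial sample size, is $\Theta((n/\log n)^{1/3})$. The constant in the lower bound depends on the degree of the polynomial.
- For every $\alpha\ge10$, the time needed to learn with factor $\alpha$ and $\varepsilon=\delta=1/10$ lies between $2^{\Omega(n/\alpha^3)}$ and $n^{O(1+n/\alpha^3)}$.

Both statements hold for every class between matroid rank functions and polymatroids, including gross substitutes valuations [2]. In particular, submodular valuations are polynomially easier to learn than XOS valuations. The factor $n^{1/3}$ also beats anything attainable by learning everywhere from polynomially many value queries, where $\tilde\Omega(\sqrt n)$ is necessary [8].

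The main tool is to contract a random union of sets of small value. This changes $f$ by only a small additive amount, but it makes the intersections of small-valued sets much cheaper.

## 2. Random contraction

Write $f(S\mid U)=f(S\cup U)-f(U)$, which is nonincreasing in $U$. Write $x(S)=\sum_{i\in S}x_i$. We use two standard facts about a polymatroid $g$.

First, order a set $S$, let $x_i$ be the marginal value of $i$ over its predecessors, and put $x_i=0$ outside $S$. This *greedy vector* satisfies $x\ge0$, $x(S)=g(S)$, and $x(W)\le g(W)$ for all $W$.

Second, call weights $a_P\ge0$ a *fractional cover* of $S$ if $\sum_{P\ni i}a_P\ge1$ for all $i\in S$. The greedy vector shows that $g(S)\le\sum_Pa_Pg(P)$ for any such cover.

**Lemma 5.** Let each set $T$ arrive according to an independent Poisson process of rate $\rho_T\ge0$. Let $U_t$ be the union of the sets that have arrived by time $t$, and put $g_t(S)=\mathbb E f(S\mid U_t)$. Then $g_t$ is a polymatroid, $g_t\le f$, and for all $S$ and $t>0$,

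$$f(S)-g_t(S)\le\mathbb Ef(U_t)\le t\sum_T\rho_Tf(T),\tag{1}$$

$$\int_0^\infty\sum_T\rho_T\,g_\tau(S\cap T)\,d\tau\le f(S),\tag{2}$$

$$\sum_T\rho_T\,g_t(S\cap T)\le f(S)/t.\tag{3}$$

*Proof.* Each $f(\cdot\mid U)$ is a polymatroid bounded by $f$, so the same holds for $g_t$. Inequality (1) follows from monotonicity and subadditivity. By submodularity,

$$\frac d{dt}\,\mathbb Ef(S\cap U_t)=\sum_T\rho_T\,\mathbb Ef(S\cap T\mid S\cap U_t)\ge\sum_T\rho_T\,g_t(S\cap T).$$

Integrating and using $f(S\cap U_t)\le f(S)$ gives (2). Since $g_t$ is nonincreasing in $t$, (3) follows. ∎

## 3. Proof of Theorem 1

Items of value zero do not affect $f$, so assume $f(T)>0$ for all $T\ne\emptyset$. We construct two coverage functions below $f$ and show that they cannot both be small.

**The first function.** This is the ellipsoidal approximation of [8] in dual form. Choose a probability distribution $\lambda$ on nonempty sets that maximizes $\sum_i\ln p_i$, where

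$$p_i=\sum_{T\ni i}\frac{\lambda_T}{f(T)^2}.$$

At the optimum every $p_i$ is positive. The directional derivative toward the point mass at $S$ is $f(S)^{-2}\sum_{i\in S}1/p_i-n$, and it is nonpositive. Thus the weights $u_i=1/(np_i)$ satisfy $\sqrt{u(S)}\le f(S)$.

The function $1-e^{-z\,u(S)}$ is the probability that $S$ meets a random set containing each $i$ independently with probability $1-e^{-zu_i}$. Coverage functions form a closed cone, so

$$\sqrt{u(S)}=\frac1{2\sqrt\pi}\int_0^\infty\bigl(1-e^{-z\,u(S)}\bigr)z^{-3/2}\,dz$$

is a coverage function.

**The second function.** Apply Lemma 5 with $\rho_T=\lambda_T/f(T)$ and define

$$c(S)=\int_0^\infty\sum_T\rho_T\max_{i\in S\cap T}g_t(\{i\})\,dt,$$

where an empty maximum is $0$. By (2), $c\le f$. For any $w\ge0$,

$$\max_{i\in S\cap T}w_i=\int_0^\infty\mathbf 1\bigl[S\cap\{i\in T:w_i>z\}\ne\emptyset\bigr]\,dz,$$

so $c$ is a coverage function.

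**Combining them.** Fix $S\ne\emptyset$ and $0<t<f(S)$. Let $x$ be a greedy vector of $g_t$ on $S$. By (1), $x(S)\ge f(S)-t$. Since $x_i\le g_t(\{i\})$ and $x(T)\le f(T)$,

$$\sum_{i\in T}x_i^2\le f(T)\max_{i\in S\cap T}g_t(\{i\}).$$

Multiply by $\lambda_T/f(T)^2$, sum over $T$, and apply Cauchy–Schwarz:

$$\sum_T\rho_T\max_{i\in S\cap T}g_t(\{i\})\ge\sum_{i\in S}p_ix_i^2\ge\frac{x(S)^2}{\sum_{i\in S}1/p_i}\ge\frac{(f(S)-t)^2}{n\,u(S)}.$$

Integrating over $0<t<f(S)$ gives

$$f(S)^3\le3n\,c(S)\,u(S).$$

Put $h=(c+2\sqrt u)/3$. Then $h\le f$, and the AM–GM inequality gives $h\ge(cu)^{1/3}\ge f/(3n)^{1/3}$. ∎

## 4. Proof of Theorem 2

Theorem 1 does not give an algorithm, because a learner cannot evaluate $g_t$. We will instead treat its values as the unknowns of a linear program.

### 4.1 Reduction to threshold tests

A *test* is a rule that accepts or rejects each subset of $[n]$. A class of tests has *gap $\gamma$* if, for every polymatroid $f$ and every $\theta\ge0$, some test in the class accepts all sets with $f\le\theta$ and rejects all sets with $f>\gamma\theta$.

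**Lemma 6.** Suppose a class of tests with $\sigma$-bit descriptions has gap $\gamma$. Then polymatroids have $2\gamma$-sketches of size $O(\sigma n\log n)$. They are PMAC-learnable with factor $2\gamma$ from $O((\sigma n\log n+\log(1/\delta))/\varepsilon)$ examples. The learner only has to find, for each of $O(n\log n)$ thresholds, a test that is correct on the sample.

*Proof.* Let $\bar f$ be $f$ rounded up to a power of two, with zero left unchanged. For nonempty $S$, the value $f(S)$ lies between $\max_{i\in S}f(\{i\})$ and $n$ times that number. So $\bar f$ takes values in

$$\Theta=\{0\}\cup\{2^j\bar f(\{i\}):i\in[n],\ 0\le j\le\lceil\log_2n\rceil\},$$

a set of size $O(n\log n)$.

Given a labelled family $\mathcal X$, choose for each $\theta\in\bar f(\mathcal X)$ a test that is correct on $\mathcal X$ for threshold $\theta$. Let $h(S)=\theta/2$, where $\theta$ is the least threshold whose test accepts $S$, or the largest threshold if none does.

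For $S\in\mathcal X$, the test for $\bar f(S)$ accepts, so $h(S)\le f(S)$. Acceptance at $\theta$ implies $f(S)\le\gamma\theta$, so $f(S)\le2\gamma h(S)$. Taking $\mathcal X=2^{[n]}$ gives the sketch.

For learning, let $\mathcal X$ be a sample of size $m$ and use the Occam argument [4]. For fixed $f$ there are at most $(2^\sigma+1)^{|\Theta|}$ possible hypotheses. One with error above $\varepsilon$ is correct on the whole sample with probability at most $e^{-\varepsilon m}$. A union bound finishes the proof. ∎

### 4.2 A balanced cover

**Lemma 7.** Let $\mathcal A$ be a nonempty family of subsets of $[n]$ with union $V$. In time $\mathrm{poly}(n,|\mathcal A|)$ we can find $T_1,\dots,T_{2n}\in\mathcal A$, with repetitions allowed, whose degrees $d_i=|\{j:i\in T_j\}|$ are positive on $V$ and satisfy $\sum_{i\in A}1/d_i\le1$ for every $A\in\mathcal A$.

*Proof.* We use local search with the harmonic potential familiar from proportional approval voting. Maintain a list of $n$ members of $\mathcal A$, with degrees $e_i$ and potential $\sum_i\sum_{j=1}^{e_i}1/j$.

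If some $A\in\mathcal A$ has $\sum_{i\in A}1/(e_i+1)>1$, append it. The potential rises by more than $1$. In the new list, the losses from deleting the individual members sum to at most $n$, so we can delete a member with loss at most $n/(n+1)$.

The potential is $O(n\log n)$, so the search stops after $O(n^2\log n)$ steps. Finally, append $n$ members that cover $V$. Then $d_i\ge e_i+1$ on $V$. ∎

### 4.3 Finding a test

Let $t=\lceil(n/k)^{1/3}\rceil$.

**Proposition 8.** Suppose we are given families $\mathcal A,\mathcal B$ such that $f\le\theta$ on $\mathcal A$ and $f>5t\theta$ on $\mathcal B$, for some unknown polymatroid $f$. In time $\mathrm{poly}(L_k,|\mathcal A|,|\mathcal B|)$ we can find a test that accepts $\mathcal A$ and rejects $\mathcal B$. It has $O(n^2+L_k\log n)$ bits and can be evaluated in time $\mathrm{poly}(L_k)$.

*Proof.* If $\mathcal A$ is empty, reject everything. Otherwise let $V=\bigcup\mathcal A$. If $\theta=0$, accept exactly the subsets of $V$. So assume, after scaling, that $\theta=1$.

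Take $T_1,\dots,T_{2n}$ from Lemma 7 and put $u_i=1/d_i$. Let $\mathcal I$ be the family of nonempty subsets of $V$ of size at most $k$. For $y\in[0,k]^{\mathcal I}$ define

$$P_y=\{x\in\mathbb R_{\ge0}^V:\ x(T_j)\le1\ \text{for all }j,\quad x(I)\le y_I\ \text{for all }I\in\mathcal I\}.$$

The test accepts $S$ if $S\subseteq V$ and $\max_{x\in P_y}x(S)\le4t$. It remains to find $y$.

*Decomposing the sets in $\mathcal A$.* For each $A\in\mathcal A$ we compute weights $\phi_I(A)\ge0$, $I\in\mathcal I$, without using $f$. Recall that $u(A)\le1$.

1. The set $G=\{i\in A:u_i>1/(kt)\}$ has fewer than $kt$ elements. Split it into at most $t$ members of $\mathcal I$ and give each weight $1$.
2. Start with $R=A\setminus G$. While some $j$ has $u(R\cap T_j)>1/t$, replace $R$ by $R\setminus T_j$. This happens at most $t-1$ times.
3. For each $j$, the vector $kt\,u$ restricted to $R\cap T_j$ has entries at most $1$ and sum at most $k$. Write it as a convex combination of indicator vectors of subsets of $R\cap T_j$ of size at most $k$. Add the coefficients of the nonempty subsets, divided by $kt$, to their weights.

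Each $i\in R$ receives total weight $d_iu_i=1$, and so does each $i\in G$. Hence $\phi(A)$ is a fractional cover of $G\cup R$, and $\sum_I\phi_I(A)\le n$. The rest of $A$ lies in at most $t-1$ of the sets $T_j$. Therefore

$$x(A)\le t-1+\sum_I\phi_I(A)\,y_I\qquad\text{for all }x\in P_y.\tag{4}$$

*The linear program.* Find $y\in[0,k]^{\mathcal I}$, and a vector $x^B\in P_y$ for each $B\in\mathcal B$ contained in $V$, such that

$$\sum_I\phi_I(A)\,y_I\le3t\quad\text{for all }A\in\mathcal A,\qquad x^B(B)>4t\quad\text{for all such }B.\tag{5}$$

All constraints are jointly linear in $y$ and the $x^B$, with rational coefficients of polynomial length. The strict inequalities are handled by maximizing a common slack, capped at $1$.

To see that (5) is feasible, apply Lemma 5 with rate $1/(2n)$ for each entry $T_j$ of the list, and let $g=g_t$. Take $y_I=g(I)$, which is at most $k$ because items of $V$ have value at most $1$. By (3) and $t^3\ge n/k$,

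$$\sum_I\phi_I(A)\,g(I)\le t\,g(A)+\frac1{kt}\sum_jg(A\cap T_j)\le t+\frac{2n}{kt^2}\le3t.$$

Let $x^B$ be a greedy vector of $g$ on $B$. It lies in $P_y$, and (1) gives $x^B(B)=g(B)\ge f(B)-t>4t$.

*Rounding.* Take any solution of (5) and round $y$ up to multiples of $1/n$. This only enlarges $P_y$, so every $B\in\mathcal B$ is rejected. Each sum in (5) grows by at most $1$, so by (4) every $A\in\mathcal A$ is accepted. The test is described by the sets $T_j$ and the rounded $y$, and is evaluated by linear programming. ∎

Lemma 6 with $\gamma=5t$ now proves Theorem 2. Each test accepts a downward closed family, so the hypothesis is monotone.

**Learning with prices.** The same factor holds in the price model of [2]. There, values are integers in $[0,H]$, and the learner sees only whether a quoted price is at most $f(S)$.

For each example, choose $\theta$ uniformly from $\Theta'=\{0,1,2,4,\dots,2^{\lceil\log_2H\rceil}\}$ and quote $\theta+1$ or $5t\theta+1$ with equal probability. A refusal of the first price puts $S$ in $\mathcal A_\theta$. A purchase at the second puts $S$ in $\mathcal B_\theta$. Apply Proposition 8 for each $\theta$.

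A test that errs on mass above $\varepsilon/|\Theta'|$ is refuted by each example with probability above $\varepsilon/(2|\Theta'|^2)$. So the union bound of Lemma 6 applies, with overhead $\mathrm{poly}(\log H)$.

## 5. Proof of Theorem 3

In this section put $\alpha=(n/\ell)^{1/3}$. The assumption $\ell\le n^{1/4}$ gives $\ell\le\alpha$. Call an object *small* if it has a description of $2^{O(\ell)}$ bits. This bound absorbs polynomial factors in $n$. By Lemma 6, it suffices to construct small tests with gap $O(\alpha)$.

### 5.1 Majorants

For threshold $0$, accept the sets all of whose items have value zero. Otherwise scale the threshold to $1$ and reject all sets not contained in $V=\{i:f(\{i\})\le1\}$. Replace $f$ by

$$S\mapsto\tfrac12\bigl(f(S\cap V)+|S|/n\bigr),$$

which costs a factor $2$ in the gap. Now $f(S)\le|S|$, and $f(\{i\}\mid U)\ge1/(2n)$ for $i\notin U$.

Every auxiliary polymatroid $g$ below is either $f(\cdot\mid U)$ or a function $g_t$ from Lemma 5 with $t\sum_T\rho_T\le\mathrm{poly}(n)$. Its nonzero values lie in $[e^{-\mathrm{poly}(n)},n]$. We store such values, and all additive constants, rounded up to powers of two. Each takes $O(\log n)$ bits.

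Call $A$ *low* if $f(A)\le1$. A *majorant* of $g$ is a function $\psi\ge g$, possibly infinite on some sets. Our goal is a small majorant of $f$ that is $O(\alpha)$ on all low sets. Thresholding it gives the required test.

The *hull* of majorants $\psi_1,\dots,\psi_m$ of $g$ is

$$\psi(S)=\min\Bigl\{\sum_Pa_P\min_j\psi_j(P):\ a\text{ is a fractional cover of }S\Bigr\}.$$

It is again a majorant of $g$, and it satisfies $\psi(S)\le\sum_Pa_P\psi(P)$ for every fractional cover $a$ of $S$. The hull of $2^{O(\ell)}$ small majorants is small. We nest this operation only to bounded depth.

**Lemma 9.** If $|X|\le D$ and $D\ge\ell$, then $g$ has a small majorant that is at most $O((D/\ell)^{2/5})\,g$ on all subsets of $X$.

*Proof.* Let $d=|X|$. If $d\le\ell$, tabulate $g$ on the subsets of $X$. Otherwise apply Theorem 2 to $g$ restricted to $X$, with $k=\lceil\ell/\log_2(2d/\ell)\rceil$, and multiply the sketch by its factor. The size is at most $(ed/k)^k\,\mathrm{poly}(n)=2^{O(\ell)}$. The factor is

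$$O\bigl(((d/\ell)\log_2(2d/\ell))^{1/3}\bigr)=O\bigl((D/\ell)^{2/5}\bigr).$$

On sets not contained in $X$, use the value $\infty$. ∎

### 5.2 Covering a constant fraction

**Lemma 10.** Let $A$ be a random low set on a finite probability space, with $s=\mathbb E|A|\ge1$. Put $\beta=s/(\alpha\ell)$. There are a random set $A'\subseteq A$ and a small majorant $\psi$ of $f$ such that

$$\mathbb E|A'|\ge s/8,\qquad\mathbb E\psi(A')=O\bigl(\alpha\min\{\beta^{1/2},\beta^{-1/17}\}\bigr).$$

*Proof of Theorem 3 from Lemma 10.* Start with any random low set $A$. Apply the lemma, replace $A$ by $A\setminus A'$, and repeat until the expected size is below $1$. The parameter $\beta$ shrinks by a factor of at least $8/7$ in each round. So there are $O(\log n)$ rounds, and their costs sum to $O(\alpha)$.

Take the hull $\psi$ of the resulting majorants and of $S\mapsto|S|$. For the original $A$ it satisfies $\mathbb E\psi(A)\le C\alpha$, with $C$ an absolute constant.

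By Markov's inequality, every family of low sets therefore has a small majorant that is at most $2C\alpha$ on half of the family. Repeating on the remaining sets handles all low sets within $n+1$ steps. The minimum of these majorants is the one we need. ∎

*Proof of Lemma 10.* Discard outcomes of probability zero. Put $M=\max\{1,\beta\}^{18/17}$ and $p_i=\Pr[i\in A]$. Items with $p_i=0$ are ignored.

**Step 1: remove clusters of items that often occur together.** Maintain a random set $R\subseteq A$, initially $R=A$. For the current $R$ and $\eta\in\{1,\frac12,\frac14,\dots\}$, define

$$\pi_{ij}=\Pr[i,j\in R]/p_i,\qquad N(i,\eta)=\{j:\pi_{ij}\ge\eta\},\qquad D(i,\eta)=\max|R\cap N(i,\eta)|,$$

where the maximum is over outcomes. Suppose some pair $(i,\eta)$ has

$$D(i,\eta)>\ell M^{5/4}\eta^{-5/8}.\tag{6}$$

Put $D=D(i,\eta)$ and $N=N(i,\eta)$. On every outcome with $|R\cap N|>D/2$, replace $R$ by $R\setminus N$. Repeat until no pair satisfies (6).

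The numbers $D(i,\eta)$ never increase, and each operation at least halves the one it treats. Only $O(n\log n)$ pairs can satisfy (6), so there are $O(n\log^2n)$ operations.

We build a majorant for each operation, using $R$ as it was just before that operation. The weights $\rho_T=\Pr[R=T]/p_i$, for $T\ni i$, have sum at most $1$, and $\rho/\eta$ is a fractional cover of $N$. By Carathéodory's theorem, we can reweight so that both properties hold with at most $n+1$ of these sets $T$. Each of them is low and satisfies $|T\cap N|\le D$.

Apply Lemma 5 with these rates and $t=(D/\ell)^{1/5}\eta^{-1/2}$. Apply Lemma 9 to $g_t$ on each $T\cap N$, and let $\hat g$ be the hull. By (1), $t+\hat g$ is a small majorant of $f$. By (3), its value at $R\cap N$ is at most

$$t+O\bigl((D/\ell)^{2/5}\bigr)\,\eta^{-1}\sum_T\rho_T\,g_t(R\cap T)\le t+O\!\left(\frac{(D/\ell)^{2/5}}{\eta t}\right)=O(t).$$

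By (6),

$$t/D=\ell^{-1}(D/\ell)^{-4/5}\eta^{-1/2}\le1/(\ell M).$$

So the cost is $O(1/(\ell M))$ per removed item. The hull $\psi$ of these majorants over all operations satisfies

$$\mathbb E\psi(A\setminus R)=O(s/(\ell M))=O(\alpha\beta/M),$$

which is within the claimed bound. If $\mathbb E|R|\le s/2$, take $A'=A\setminus R$ and we are done. From now on, $R$ is the final remainder and $\mathbb E|R|>s/2$.

**Step 2: store most intersections.** Let $q_i=\Pr[i\in R]$. Call $i$ *frequent* if $q_i\ge\max\{p_i,s/n\}/8$. The other items contribute at most $s/4$ to $\sum_iq_i$, so the frequent items contribute at least $s/4$. By Carathéodory's theorem, there is a distribution $\nu$ on at most $n+1$ possible values $T$ of $R$ with $\sum_{T\ni i}\nu_T=q_i$ for all $i$.

Fix $T$ in the support of $\nu$ and a frequent $i\in T$. List $T$ as $j_1,j_2,\dots$ in nonincreasing order of $\pi_{ij}$. If $\eta\le\pi_{ij_r}<2\eta$, then $r\le D(i,\eta)\le\ell M^{5/4}\eta^{-5/8}$. Hence

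$$\Pr[j_r\in R\mid i\in R]\le8\pi_{ij_r}\le16M^2(\ell/r)^{8/5}.\tag{7}$$

The items $j_r$ with $r\le\ell M^2$ form the *head* of $(T,i)$, and the rest form its *tail*. Give a tail item $j_r$ the *length* $2\log_2(r/\ell)$, which lies in $(0,2\ell]$. Call a subset of the tail *short* if its total length is at most $4\ell$.

Summing $2^{-\text{length}}$ over all subsets of the tail shows that the number of short subsets is at most

$$2^{4\ell}\prod_{r>\ell}\bigl(1+(\ell/r)^2\bigr)\le2^{4\ell}e^{\ell}.$$

A tail subset of length $\Lambda$ splits greedily into at most $1+\Lambda/(2\ell)$ short subsets.

By (7) and the bound $\log_2z=O(z^{1/60})$, the expected length of $R\cap\text{tail}$ given $i\in R$ is at most

$$O(M^2)\sum_{r>\ell M^2}(\ell/r)^{19/12}\le C_0\,\ell M^{5/6}$$

for an absolute constant $C_0$. Call $T$ *good for $R$* if, for some frequent $i\in R\cap T$, the part of $R$ in the tail of $(T,i)$ has length at most $4C_0\ell M^{5/6}$. By Markov's inequality, every frequent $i\in T$ satisfies

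$$\Pr[T\text{ is not good for }R\mid i\in R]\le1/4.\tag{8}$$

For any of our polymatroids $g$, define a small majorant $\hat g$ as follows. For every pair $(T,i)$, apply Lemma 9 on the head and tabulate $g$ on the short subsets of the tail. Then take the hull.

If $T$ is good for $R$, then $R\cap T$ splits into a subset of a head and $O(M^{5/6})$ short sets. The head costs a factor $O(M^{4/5})$, and each part has $g$-value at most $g(R\cap T)$. Thus

$$\hat g(R\cap T)=O(M^{5/6})\,g(R\cap T)\qquad\text{whenever $T$ is good for $R$.}\tag{9}$$

Let $A'$ consist of the frequent $i\in R$ for which the good sets $T\ni i$ have $\nu$-mass at least $q_i/2$. By (8) and Markov's inequality, $\Pr[i\in A'\mid i\in R]\ge1/2$ for frequent $i$. So $\mathbb E|A'|\ge s/8$.

For $Q\subseteq A'$, put $a_T=2\nu_T\max_{i\in Q\cap T}1/q_i$ if $T$ is good for $R$, and $a_T=0$ otherwise. By the definition of $A'$, the sets $R\cap T$ with weights $a_T$ fractionally cover $Q$. Moreover,

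$$a_T\le\frac{16n}{s}\,\nu_T,\qquad\sum_Ta_T\le2|Q|.\tag{10}$$

**Step 3: the case $\beta\ge1$.** Take $Q=A'$. Apply Lemma 5 with rates $\nu_T$ and $t=\alpha\beta^{-1/17}$, and let $g=g_t$. By (1), $\psi=t+\hat g$ is a small majorant of $f$. By (9), (10) and (3),

$$\psi(A')\le t+O\!\left(\frac{M^{5/6}\,n}{st}\right)=O(t),$$

because $n/s=\alpha^2/\beta$ and $M^{5/6}=\beta^{15/17}$.

**Step 4: the case $\beta<1$.** Now $M=1$. Put $t=\alpha\sqrt\beta$. Here we store many individual contractions instead of their average.

Fix a value of $R$ and a set $Q\subseteq A'$ with $|Q|\le2s$. Call a set $U$ *useful* for $(R,Q)$ if

$$Y(U):=f(U)+\sum_Ta_T\,f(R\cap T\mid U)\le12t.$$

Let $\mathbb P$ be the law of independent Poisson counts with means $t\nu_T$. Let $\mathbb P'$ be the law with means $t\nu_T+a_T/t$. In both cases, $U$ is the union of the sets $T$ with positive count. The law $\mathbb P$ does not depend on $(R,Q)$.

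By (10) and $\ell\le\alpha$,

$$\sum_Ta_T/t\le4s/t=4\ell\sqrt\beta\le4t.$$

Apply Lemma 5 at time $1$, with the means of $\mathbb P'$ as rates. It gives $\mathbb E'f(U)\le5t$ and $\sum_Ta_T\,\mathbb E'f(R\cap T\mid U)\le t$. So $U$ is useful with $\mathbb P'$-probability at least $1/2$.

For $m'\ge m>0$, the relative entropy of $\mathrm{Poisson}(m')$ with respect to $\mathrm{Poisson}(m)$ is $m'\ln(m'/m)-m'+m$, which is at most $(m'-m)\ln(m'/m)$. Using (10) and $n/(st^2)=\beta^{-2}$,

$$\mathrm{KL}(\mathbb P'\,\|\,\mathbb P)\le4\ell\sqrt\beta\,\ln(1+16\beta^{-2})=O(\ell).$$

By data processing, every event $E$ satisfies $\mathrm{KL}(\mathbb P'\|\mathbb P)\ge\mathbb P'(E)\ln(1/\mathbb P(E))-\ln2$. Therefore $U$ is useful with $\mathbb P$-probability at least $2^{-O(\ell)}$. There are at most $4^n$ pairs $(R,Q)$. So some list of $2^{O(\ell)}$ draws from $\mathbb P$ contains a useful set for every pair.

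For each $U$ in this list, put $g=f(\cdot\mid U)$. Then $f(U)+\hat g$ is a small majorant of $f$, and by (9) its value at $Q$ is $O(Y(U))$. The hull $\psi$ of these majorants therefore has $\psi(Q)=O(t)$ for every pair $(R,Q)$.

Finally, $A'$ splits into at most $1+|A'|/s$ sets of size at most $2s$. Hence $\mathbb E\psi(A')=O(t)=O(\alpha\sqrt\beta)$. ∎

## 6. Proof of Theorem 4

The matroids below are those of Balcan and Harvey [3]. We define them through a rank formula of the form also used in [9].

Let $a\ge2$ and $b\ge3$ be integers with $110a^3b\le n$. Put $s=ab$, $q=110a^2$ and $K=2^{b-2}$. Fix $s$ disjoint blocks of $q$ items each. Form $A_1,\dots,A_K$ independently, each by picking one uniform item from every block. Write $A(J)=\bigcup_{j\in J}A_j$.

**Expansion.** With probability at least $2/3$,

$$|A(J)|\ge(s-b/2)|J|\qquad\text{whenever }|J|\le4a+1.\tag{11}$$

To see this, fix $J$ of size $m$, where $1\le m\le5a$, and expose its $ms$ choices in turn. Each repeats an earlier item with conditional probability at most $m/q$. With $z=\lceil mb/2\rceil$, the probability of at least $z$ repeats is at most

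$$\binom{ms}{z}(m/q)^z\le(2eam/q)^z\le4^{-z}\le2^{-mb}.$$

The union bound gives failure probability at most $\sum_{m\ge1}K^m2^{-mb}=1/3$.

**The matroids.** Assume (11). For $Z\subseteq[K]$ define

$$F(S,J)=|S\cup A(J)|-(s-b)|J|,\qquad r_Z(S)=\min\Bigl\{s,\ \min_{J\subseteq Z,\ |J|\le4a}F(S,J)\Bigr\}.$$

By (11), $F(S,J)\ge b|J|/2$ for the sets $J$ in this minimum. Thus $r_Z$ is integral and monotone, with $0\le r_Z(S)\le|S|$, and all its singleton values are $1$. Directly from the definition,

$$F(S,J)+F(S',J')\ge F(S\cup S',J\cup J')+F(S\cap S',J\cap J').$$

If $r_Z(S)$ and $r_Z(S')$ are both below $s$, their minimizers $J,J'$ have size below $2a$. Then $J\cup J'$ is allowed in the minimum, and the submodular inequality for $S,S'$ follows. If either value equals $s$, that inequality follows from monotonicity. So $r_Z$ is a matroid rank function.

If $j\notin J$ and $J\ne\emptyset$, then (11) applied to $J\cup\{j\}$ gives $F(A_j,J)\ge s+b(|J|-1)/2\ge s$. Also $F(A_j,\emptyset)=s$ and $F(A_j,\{j\})=b$, while $F(A_j,J)\ge b$ for $|J|\ge2$. Therefore

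$$r_Z(A_j)=b\ \text{ for }j\in Z,\qquad r_Z(A_j)=ab\ \text{ for }j\notin Z.$$

**Sketching and learning.** Take $a=\lfloor\alpha\rfloor+1\le2\alpha$, and $b$ as in the theorem. No number $\alpha$-approximates both $b$ and $ab$. So the $2^K$ functions $r_Z$ need distinct sketches, and one of these has at least $K$ bits.

For learning, choose $Z$ uniformly at random and use the uniform distribution on $A_1,\dots,A_K$. After at most $K/2$ examples, at least half of the labels are still independent and uniform. The expected error is thus at least $1/4$, which exceeds $\varepsilon+\delta$.

**Coverage functions.** For large $n$, take $b=\lceil3\log_2n\rceil+2$ and $a=\lfloor(n/(110b))^{1/3}\rfloor$, so that $K\ge n^3$. Let $Z$ be the first half of $[K]$.

A set $W$ that meets some block meets each $A_j$ independently with the same probability, which is at least $1/n$. By Chernoff bounds and a union bound over all $W$, with probability $1-o(1)$ every $W$ meets at most three times as many $A_j$ with $j\notin Z$ as with $j\in Z$. Fix sets $A_j$ with this property that also satisfy (11).

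Every coverage function $h$ then satisfies

$$\sum_{j\notin Z}h(A_j)\le3\sum_{j\in Z}h(A_j).$$

If $h\le r_Z\le\alpha h$, this gives $ab/\alpha\le3b$. Hence $\alpha\ge a/3=\Omega((n/\log n)^{1/3})$. ∎

## 7. What remains

The optimal factor is now known up to a constant for polynomial sketch size and polynomial sample size. For polynomial running time, and for approximation by a single coverage function, our upper and lower bounds differ by a factor $O((\log n)^{1/3})$.

The Poisson-clock calculation in Lemma 5 is related to the one used by Calinescu, Chekuri, Pál and Vondrák [5] to compare continuous extensions of submodular functions. Apart from standard facts about linear programming, convexity and probability, the proofs above use no outside results.
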